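\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}\newcommand{\A}{\mathbb A}\newcommand{\W}{\mathbb W}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\z}{\mathbf z}\newcommand{\eps}{\varepsilon}\newcommand{\bX}{\overline X}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Sym}{Sym}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{MainTheorem}[Theorem]{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title[A uniform equation for the exceptional locus]{An algebraic equation for the exceptional locus\\ of canonically polarized manifolds:\\ uniform degree bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

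\begin{abstract}
Let $X$ be a complex projective manifold of dimension $n$ with ample canonical bundle. We show that one divisor of $|e_nK_X|$ contains all positive-dimensional subvarieties that are not of general type, and that every curve not contained in it satisfies $K_X\cdot C\leqslant c_n(2g-2)$. The constants $e_n$ and $c_n$ depend only on $n$. For every smooth hypersurface of degree $d\geqslant n+3$ in $\P^{n+1}$, this gives an equation of degree $O_n(d)$, which is the optimal order. The proof uses Witt jets, following OpenAI. Zariski dense entire curves are not excluded.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\bf Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and of general type. According to the conjecture of Green--Griffiths \cite{GG} and Lang \cite{La}, all nonconstant holomorphic maps $\C\to X$ land in one proper algebraic subset. Lang also predicted what the smallest such subset is. It should be the \emph{exceptional locus}, the union of the positive-dimensional subvarieties that are not of general type.

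The classical approach has two steps. The first is to find differential equations satisfied by entire curves. Merker \cite{Me} carried it out for every smooth hypersurface of degree $d\geqslant n+3$ in $\P^{n+1}$, and Demailly \cite{De11} for every manifold of general type. The second step should produce an \emph{algebraic} equation, together with a bound on its degree. Here we bound the degree of an equation for the exceptional locus by a constant that involves nothing but the dimension.

\begin{MainTheorem}\label{main}
For every $n\geqslant1$ there are effectively computable integers $e_n,c_n\geqslant1$ with the following property. Every complex projective manifold $X$ of dimension $n$ with $K_X$ ample carries a divisor
\[
\Delta\in|e_nK_X|
\]
such that:

\smallskip
{\sf Firstly,} $\Delta$ contains every irreducible subvariety of positive dimension that is not of general type.

\smallskip
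{\sf Secondly,} every irreducible curve $C\not\subset\Delta$, of geometric genus $g$, satisfies
\[
K_X\cdot C\leqslant c_n\,(2g-2).
\]
\end{MainTheorem}

In Merker's setting this reads as follows. No genericity is assumed.

\begin{Corollary}\label{hyp}
For every smooth hypersurface $X\subset\P^{n+1}$ of degree $d\geqslant n+3$, some homogeneous polynomial of degree $e_n(d-n-2)$ vanishes on the exceptional locus of $X$ and not on $X$.
\end{Corollary}

The order in $d$ cannot be lowered when $n\geqslant2$. On the Fermat hypersurface, the $d$ hyperplane sections $z_0=\zeta z_1$ with $\zeta^d=-1$ are cones, so any such polynomial has degree at least $d$.

Guo, Hou and Xie \cite[Theorem 1.1]{GHX1} proved that a surface of general type has no Zariski dense entire curve. Together with the uniformization theorem, this gives:

\begin{Corollary}
In the Main Theorem, $\Delta$ contains every nonconstant entire curve whose Zariski closure has dimension at most $2$. If $n=3$, every nonconstant entire curve either lies in $\Delta$ or is Zariski dense.
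\end{Corollary}

These results fall short of the Green--Griffiths conjecture. For $n\geqslant3$ we do not exclude Zariski dense entire curves, even in hypersurfaces. If the conjecture is proved, then $\Delta$ will contain all entire curves.

Let us place the theorem among earlier results. For \emph{generic} hypersurfaces of large degree, the second step was achieved by Diverio--Merker--Rousseau \cite{DMR}, and later with polynomial bounds by B\'erczi--Kirwan \cite{BK}. Almost every hypersurface of large dimension in the range of Kobayashi's conjecture is now known to be hyperbolic \cite{GHX3}. On surfaces with $c_1^2>c_2$, Bogomolov \cite{Bo} bounded the curves of given genus, and Miyaoka \cite{Mi08} gave explicit bounds.

The closest work is that of OpenAI on Vojta's conjecture \cite{OAI}, which we know through the accounts in \cite[\S1]{GHX1}, \cite[\S1.4]{GHX2} and \cite[\S2]{RD}. By these accounts, it proves that the exceptional locus of any variety of general type is a proper closed subset, and it proves a geometric Vojta inequality for curves. It also places each exceptional curve in a hypersurface whose degree stays bounded in algebraic families of varieties. Thus \emph{the qualitative content of the Main Theorem, and the idea of attacking it with Witt jets, belong to \cite{OAI}}, and several lemmas below may have counterparts there. What we claim as new is a single divisor, and constants that are independent of $X$, although the volume $K_X^n$ is unbounded. We use no statement of \cite{OAI}.

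We now describe the proof. After specialization, $X$ is defined over the Witt ring of $\overline{\mathbb F}_p$. Jets of discs are replaced by points with values in Witt vectors of length $\kappa+1$, as in Greenberg \cite{Gr} and Buium \cite{Bu}. Section 2 sets up the corresponding bundles $\cE_m$ of jet polynomials. Three facts are then combined.

\smallskip
$\bullet$ There is a nonzero section $P$ of $\cE_m\otimes K_X^{-\tau m}$, with $\kappa$ and $\tau>0$ depending only on $n$ (Section 3). The canonical class appears because the weights of a typical monomial are nearly equal, as in \cite{GG,De11,Ca,OAI}.

$\bullet$ Above curves of small genus, and above suitable curves in subvarieties not of general type, $P$ vanishes to an order proportional to $m$ (Section 4).

$\bullet$ Such vanishing can occur only above proper subvarieties of total degree $O_n(K_X^n)$ (Section 6). This is a zero estimate in the style of Philippon \cite{Ph} and Faltings \cite{Fa}.

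\smallskip
Every estimate has to be linear in $K_X^n$, so that the volume cancels at the end (Section 7). For this reason the zero estimate is carried out on $X$ itself, by means of a bound for poles along a ramification divisor (Section 5). Section 8 shows that the common zeros of ordinary jet differentials cannot yield the theorem, even for generic varieties.

\section{\bf Universal combinatorics of Witt jets}

Fix a prime $p$ and an integer $\kappa\geqslant1$. Put $k=\overline{\mathbb F}_p$ and let $W$ be its Witt ring. A bar denotes the special fibre of a $W$-scheme, and $F$ is the absolute Frobenius.

\subsection{Order functions}
For a $k$-algebra $A$, let $\W(A)$ be the ring of Witt vectors
\[
a=(a_0,\dots,a_\kappa)=\textstyle\sum_iV^i[a_i].
\]
The vectors with $a_0$ in a given nilpotent ideal form a nilpotent ideal.

An \emph{order function} on $A$ is a map $v\colon A\to\R\cup\{\infty\}$ with $v(0)=\infty$, $v(1)=0$, and
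\[
v(a-b)\geqslant\min(v(a),v(b)),\qquad v(ab)\geqslant v(a)+v(b).
\]
The following construction is the Gauss norm of \cite{DLZ}.

\begin{Lemma}\label{gauss}
If $v$ is an order function on $A$ and $c\geqslant0$, then
\[
v_c(a):=\min_i\big(p^{-i}v(a_i)+ci\big)
\]
is an order function on $\W(A)$.
\end{Lemma}

\begin{proof}
Suppose $v_c(a),v_c(b)\geqslant t$. For $j\leqslant i$, both $v(a_j)$ and $v(b_j)$ are at least $p^j(t-ci)$. The component $(a-b)_i$ is a polynomial in these elements, isobaric of weight $p^i$ when $a_j,b_j$ have weight $p^j$. Hence $v_c(a-b)\geqslant t$. For products, expand both factors and use the identity $V^i[a]\cdot V^j[b]=V^{i+j}[a^{p^j}b^{p^i}]$, valid in characteristic $p$.
\end{proof}

\subsection{Weighted jet polynomials}
Let $X$ be smooth over $W$, of relative dimension $n$. Its jet space $JX$ is the $k$-scheme defined by $JX(A)=X(\W(A))$.

A \emph{chart} is an affine open $U\subset X$ with an \'etale map $x\colon U\to\A^n_W$. Let $\z,\z'$ be two points of $U$ with values in a $W$-algebra, which agree modulo a nilpotent ideal. For $g\in\cO(U)$, Taylor's formula reads
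\begin{equation}\label{taylor}
g(\z')=\sum_\alpha g_\alpha(\z)\,\big(x(\z')-x(\z)\big)^\alpha,
\end{equation}
where the $g_\alpha\in\cO(U)$ are the Hasse derivatives of $g$.

Since $x$ is \'etale, $JU=\overline U\times\A^{n\kappa}$. Its universal point $\z$ has
\[
x(\z)=(x,x^{(1)},\dots,x^{(\kappa)}).
\]
We give weight $ip^i$ to each of the $n$ variables $x^{(i)}_j$, and weight $0$ to $\cO(\overline U)$.

\begin{Lemma}\label{chain}
Let $g\in\cO(U)$ and $1\leqslant i\leqslant\kappa$. The $i$-th component $g^{(i)}$ of $g(\z)$ has weighted degree at most $ip^i$, and
\[
g^{(i)}=\sum_j\Big(\frac{\partial g}{\partial x_j}\Big)^{p^i}x_j^{(i)}+\text{a polynomial in }x^{(1)},\dots,x^{(i-1)}.
\]
\end{Lemma}

\begin{proof}
Apply \eqref{taylor} at the point with coordinates $(x,0,\dots,0)$. The increment is $(0,x^{(1)},\dots,x^{(\kappa)})$. The degree bound is then Lemma \ref{gauss}, with $v=-\deg$ and $c=1$.

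For the formula, truncate to length $i+1$. The vectors $V^i[b]$ then form an ideal of square zero, and $a\cdot V^i[b]=V^i[a_0^{p^i}b]$. Apply \eqref{taylor} with the increment $V^i[x^{(i)}]$.
\end{proof}

Consequently, the functions on $JX$ of weighted degree at most $m$ form a vector bundle $\cE_m=\cE_m(X)$ on $\bX$. Morphisms of smooth $W$-schemes preserve this degree bound.

Order the multidegrees $(\ell_\kappa,\dots,\ell_1)$ in $x^{(\kappa)},\dots,x^{(1)}$ lexicographically. By the lemma, the highest part of a jet polynomial transforms as a tensor. This proves the following analogue of the Green--Griffiths filtration.

\begin{Proposition}\label{graded}
The bundle $\cE_m$ has a filtration with graded bundle
\[
\bigoplus_{\sum ip^i\ell_i\leqslant m}\ \bigotimes_{i=1}^\kappa\Sym^{\ell_i}F^{i*}\Omega_{\bX}.
\]
\end{Proposition}

\subsection{The index}
Let $\eps=(\eps^{(0)},\dots,\eps^{(\kappa)})$ be an $n$-tuple of Witt vectors with indeterminate components. Give \emph{order} $p^i$ to $\eps_j^{(i)}$, and write $\|\beta\|$ for the order of a monomial $\eps^\beta$.

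For a point $\z$ of $JU$, let $\z\oplus\eps$ be its formal deformation with coordinates $x(\z)+\eps$, the sum being taken in Witt vectors. For a function $P$ on $JU$, expand
\[
P(\z\oplus\eps)=\sum_\beta P_\beta(\z)\,\eps^\beta,\qquad
\ind_\z P:=\min\{\|\beta\|:P_\beta(\z)\neq0\}.
\]
Among the terms of order $\ind_\z P$, those of lexicographically highest multidegree in $\eps^{(\kappa)},\dots,\eps^{(0)}$ form the \emph{leading block}. Let $\partial_{ij}P$ be the coefficient of $\eps_j^{(i)}$. The $\partial_{ij}$ are the lifts of the invariant vector fields of the additive group $\W^n$, and they trivialize the tangent bundle of $JU$.

\begin{Lemma}\label{index}
{\rm(a)} If $P$ has weighted degree at most $m$, so does each $P_\beta$.

{\rm(b)} The index does not depend on the chart. A leading block of multidegree $(b_\kappa,\dots,b_0)$ transforms as an element of $\bigotimes_{i=0}^\kappa\Sym^{b_i}F^{i*}\Omega_{\bX}$.

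{\rm(c)} One has $\ind_\z P_\beta\geqslant\ind_\z P-\|\beta\|$.

{\rm(d)} One has $\partial_{ij}^{\,p}=\partial_{i+1,j}$ for $i<\kappa$.
\end{Lemma}

\begin{proof}
(a) Apply Lemma \ref{gauss} to $x(\z)+\eps$, with $v=-\deg$, $c=1$, and $\eps$ of weight $0$.

(b) In another chart $y$, the same deformation has the increment $\eps'=\sum_{|\alpha|\geqslant1}y_\alpha(\z)\eps^\alpha$. Apply Lemma \ref{gauss} with $v$ the order in $\eps$ and $c=0$. It shows that $\eps'^{(i)}$ has order at least $p^i$. Its part of order $p^i$ is a linear form in $\eps^{(i)}$ plus a polynomial in $\eps^{(0)},\dots,\eps^{(i-1)}$. As in Lemma \ref{chain}, the matrix of the linear form consists of the $p^i$-th powers of the entries of $\partial y/\partial x$.

(c) The series $P_\beta(\z\oplus\eps)$ is the coefficient of $\eps'^\beta$ in $P(\z\oplus(\eps+\eps'))$, where $\eps'$ is now a second indeterminate. It remains to recall that Witt addition is isobaric.

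(d) It suffices to treat the group $\W$. The field $\partial_i^p$ is invariant, and it is homogeneous of degree $-p^{i+1}$ when $x^{(l)}$ has degree $p^l$. So it is a constant multiple of $\partial_{i+1}$. On the subgroup $V^i\W$ we have $\partial_ix^{(i)}=1$ and $\partial_ix^{(i+1)}=-(x^{(i)})^{p-1}$. The constant is therefore $-(p-1)!=1$.
\end{proof}

Multiplying $P$ by a unit of $\cO_{\bX}$ keeps its index and multiplies its leading block by the value of the unit. So both notions apply to sections of $\cE_m$ twisted by a line bundle.

\section{\bf Existence of negatively twisted jet differentials}

In Sections 3 to 6, $X$ is smooth and projective over $W$, with connected fibres of dimension $n$. We write $K$ for its relative canonical class and assume that $H:=rK$ is very ample, for some integer $r\geqslant1$. Then $\Omega_{\bX}(2H)$ is globally generated.

\begin{Theorem}\label{exist}
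There are an integer $\kappa$ and a rational number $\tau\in(0,1)$, depending only on $n$ and $r$, such that
\[
H^0\big(\bX,\cE_m\otimes K^{-\tau m}\big)\neq0
\]
for all sufficiently large and divisible $m$.
\end{Theorem}

The threshold for $m$ may depend on $X$ and $p$. We need the algebraic Morse inequality in a uniform form.

\begin{Lemma}\label{morse}
Let $D_1,\dots,D_s$ be globally generated line bundles on an integral projective $k$-scheme of dimension $n$. If $A$ and $B$ are combinations of the $D_i$ with integer coefficients in $[0,T]$, then
\[
(h^0-h^1)(A-B)\geqslant\frac{A^n-nA^{n-1}\cdot B}{n!}-O(T^{n-1}).
\]
\end{Lemma}

\begin{proof}
Let $Z$ be a fixed closed subscheme of dimension $q$. By Fujita's vanishing theorem \cite{Fuj}, valid in any characteristic, there is a very ample divisor $G$ on $Z$ with $H^i(Z,G+A)=0$ for all $i>0$ and all nef $A$. For $i>0$ we get $h^i(Z,A)\leqslant h^{i-1}(G,G+A)=O(T^{q-1})$. Hence $h^0(Z,A)=A^q\cdot Z/q!+O(T^{q-1})$. This settles the case $B=0$.

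Fix divisors $Z_i\in|D_i|$ and subtract the terms of $B$ one at a time. Suppose $B'$ has already been subtracted. By the restriction sequence, subtracting $D_i$ lowers $h^0-h^1$ by at most $h^0(Z_i,A-B')$. Since $B'$ is globally generated, this is at most
\[
h^0(Z_i,A)=\frac{A^{n-1}\cdot D_i}{(n-1)!}+O(T^{n-2}).
\]
Add up these losses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
\emph{A flag.} Choose generically independent sections $s_1,\dots,s_n$ of $\Omega_{\bX}(2H)$. They define a rational section of the flag bundle. Let $X'$ be the closure of its image. The map $X'\to\bX$ is proper and birational, so pullback does not change the space of sections of a vector bundle.

On $X'$ the bundle $\Omega_{\bX}(2H)$ has subbundles $G_j$ of rank $j$, with $s_1,\dots,s_j\in G_j$. Put $N_j=\det(\Omega_{\bX}(2H)/G_j)$. It is globally generated, and $K+2nH-N_j=\det G_j$ is effective. The pullback of $\Omega_{\bX}$ thus has line quotients
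\[
L_j=A_j-B_j,\qquad A_j:=N_{j-1},\qquad B_j:=N_j+2H,\qquad\textstyle\sum_jL_j=K.
\]
All $A_j$ and $B_j$ are globally generated. With $\rho=2r(n+1)+1$, both $\rho K-A_j$ and $\rho K-B_j$ are effective.

\emph{The graded pieces.} Put
\[
h_\kappa=\sum_{i=1}^\kappa\frac1i,\qquad\tau=\frac{h_\kappa}{2(n\kappa+1)},\qquad t=\tau m,
\]
and take $m$ such that $t$ is a multiple of $r$. By Proposition \ref{graded}, the pullback of $\cE_m\otimes K^{-t}$ is filtered with line quotients
\[
tK+\sum_j(w_j-2t)L_j,\qquad w_j=\sum_{i=1}^\kappa p^ia_{ij}.
\]
They are indexed by the arrays of integers $a_{ij}\geqslant0$ with $\sum ip^ia_{ij}\leqslant m$.

Set $\sigma=t^{-1}\sum_j|w_j-2t|$. Separate the terms according to the signs of $w_j-2t$. Each quotient becomes $A-B$ as in Lemma \ref{morse}, where $A-tK$ is nef, and $t(1+\rho\sigma)K-A$ and $t\rho\sigma K-B$ are effective. An intersection number of nef classes does not decrease when one factor is replaced by a nef class exceeding it by an effective divisor. Therefore
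\begin{equation}\label{piece}
(h^0-h^1)(A-B)\geqslant\frac{t^nK^n}{n!}\Big[1-n\rho\sigma(1+\rho\sigma)^{n-1}\Big]-O(m^{n-1}).
\end{equation}
The $h^0$ of a filtered bundle is at least the sum of $h^0-h^1$ over its quotients. So it suffices to show that the mean of the bracket has a positive limit as $m\to\infty$.

\emph{Averaging.} The points $u_{ij}=ip^ia_{ij}/m$ become equidistributed in the simplex $\{u_{ij}\geqslant0,\ \sum u_{ij}\leqslant1\}$. In these variables
\[
\sigma=\tau^{-1}\sum_j|\xi_j|,\qquad\xi_j=\sum_i\frac{u_{ij}}i-2\tau,
\]
and $p$ no longer appears.

Take $n\kappa+1$ independent standard exponential variables $E_0$, $E_{ij}$, with sum $S$. Then $(E_{ij}/S)$ is uniform on the simplex and independent of $S$. We have
\[
S\xi_j=\sum_i\frac{E_{ij}-1}i-2\tau\,(S-n\kappa-1).
\]
This is a combination of independent centred exponential variables. Its coefficients have $\ell^2$-norm at most $\pi/\sqrt6+h_\kappa/\sqrt{n\kappa+1}\leqslant3$. By the Marcinkiewicz--Zygmund inequality, its $L^n$-norm is at most an explicit constant $M_n$. By independence,
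\[
M_n\geqslant\|S\|_n\,\|\xi_j\|_n\geqslant(n\kappa+1)\,\|\xi_j\|_n.
\]
Thus $\|\sigma\|_n\leqslant2nM_n/h_\kappa$. For $\kappa$ large in terms of $n$ and $r$, the limiting mean of the bracket in \eqref{piece} is at least $1/2$.
\end{proof}

\section{\bf Vanishing to high order above curves}

Put $\lambda=2r(n-1)+1$. The bundle $T_{\bX}\otimes K^\lambda=\Lambda^{n-1}(\Omega_{\bX}(2H))$ is globally generated.

\begin{Theorem}\label{vanish}
Let $P$ be a nonzero section of $\cE_m\otimes K^{-\tau m}$, and let $Y\to X$ be a morphism of smooth $W$-schemes. Let $u\colon C\to\overline Y$ be a map from a smooth connected projective $k$-curve, with $K\cdot C>0$. Suppose that $u^*T_{\overline Y}\otimes N$ is globally generated, for a line bundle $N$ with
\[
0\leqslant\deg N\leqslant\tfrac\tau2\,K\cdot C.
\]
Then $\ind_\z P\geqslant\tau m/(2\lambda)$ at every point $\z$ in the image of $C\times_{\overline Y}JY\to JX$.
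\end{Theorem}

\begin{proof}
The scheme $C\times_{\overline Y}JY$ is locally the product of an open subset of $C$ with an affine space, so it is integral. Let $\nu$ be the index of $P$ at its generic point. The index is at least $\nu$ at all its points.

By Lemma \ref{index}(a),(b), the generic leading block is a nonzero global section on $C$ of
\[
u^*\cE_m(Y)\otimes\bigotimes_{i=0}^\kappa\Sym^{b_i}F^{i*}\Omega_{\bX}\otimes K^{-\tau m},\qquad\sum_ip^ib_i=\nu.
\]
Take its highest part for the filtration of Proposition \ref{graded} on $Y$. We obtain a nonzero section on $C$ of
\[
\bigotimes_{i=1}^\kappa\Sym^{\ell_i}F^{i*}\Omega_{\overline Y}\otimes\bigotimes_{i=0}^\kappa\Sym^{b_i}F^{i*}\Omega_{\bX}\otimes K^{-\tau m},\qquad \ell:=\sum_ip^i\ell_i\leqslant m.
\]
View it as a polynomial in one vector variable for each symmetric factor. Substitute for these variables the Frobenius pullbacks of independent general sections of $u^*T_{\overline Y}\otimes N$ and of $T_{\bX}\otimes K^\lambda$. By global generation, the result is a nonzero section of $N^\ell\otimes K^{\lambda\nu-\tau m}$. Its degree is nonnegative, so
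\[
0\leqslant m\deg N+(\lambda\nu-\tau m)\,K\cdot C\leqslant\Big(\lambda\nu-\frac{\tau m}2\Big)K\cdot C.\qedhere
\]
\end{proof}

\section{\bf Poles of the derived polynomials}

Fix sections $z_0,\dots,z_n$ of $H$ that define a finite map $X\to\P^n_W$, generically \'etale on the special fibre. Let $R\in|K+(n+1)H|$ be its ramification divisor. We use the chart
\[
U=X\setminus(R\cup\{z_0=0\}),\qquad x_j=z_j/z_0.
\]

\begin{Proposition}\label{poles}
Let $P\in H^0(\bX,\cE_m)$. In this chart, the coefficients of $P_\beta$, as a polynomial in $x^{(1)},\dots,x^{(\kappa)}$, belong to $H^0\big(\bX,\cO(2(m+\|\beta\|)R)\big)$.
\end{Proposition}

\begin{proof}
Let $\cO$ be the local ring of a prime divisor of $\bX$. Let $v$ be its valuation, and $\varrho\geqslant0$ the multiplicity of $\overline R$ along it. Work modulo the monomials in $\eps$ of large order, and put
\[
A_0=\cO[x^{(1)},\dots,x^{(\kappa)},\eps]\ \subset\ A=k(\bX)[x^{(1)},\dots,x^{(\kappa)},\eps].
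\]
Extend $v$ to an order function on $A$ by taking the minimum over monomials, with $v(x^{(i)}_j)=0$ and $v(\eps^\beta)=2\varrho\|\beta\|$. By Lemma \ref{gauss},
\[
\Lambda:=\{a\in\W(A):v_{2\varrho}(a)\geqslant0\}
\]
is a ring containing $\W(A_0)$. Let $\z'=\z\oplus\eps\in X(\W(A))$ be the deformed universal point. We claim that $g(\z')\in\Lambda$ for every function $g$ on $X$ that is regular at the generic point of our divisor.

Choose affine coordinates $x'$ on $\P^n$ that are regular there. Then $x'(\z')\in\W(A_0)^n$. This is clear if $x'=x$. Otherwise we may assume that $x'_1=1/x_1$ and $x'_j=x_j/x_1$ for $j>1$. Write $x_j(\z')=[x_j]+\nu_j$, with $\nu_j\in\W(A_0)$ nilpotent. The assertion follows from
\[
x'_1(\z')=\frac{[x_1']}{1+[x_1']\nu_1},\qquad x'_j(\z')=\frac{[x_j']+[x_1']\nu_j}{1+[x_1']\nu_1}.
\]

Lift the canonical $\cO$-point of $X$ to a point $\z_0\in X(\W(\cO))$, and put $b=x'(\z')-x'(\z_0)$. The components of $b$ lie in $A_0$, and those of index $0$ vanish at $\eps=0$. Hence $v_{2\varrho}(b)\geqslant2\varrho$.

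Let $y$ be a chart at the generic point of the divisor, and put $w=y(\z')-y(\z_0)$. By \eqref{taylor},
\[
Mw+\sum_{|\alpha|\geqslant2}x'_\alpha(\z_0)\,w^\alpha=b,\qquad M=\frac{\partial x'}{\partial y}(\z_0).
\]
The component $\varpi$ of index $0$ of $\det M$ has valuation $\varrho$. We have $v_{2\varrho}(\det M-[\varpi])\geqslant2\varrho$. So $\det M=[\varpi](1+\nu)$ with $\nu\in\Lambda$ nilpotent, and $[\varpi]M^{-1}$ has entries in $\Lambda$. For $w'=[\varpi]^{-1}w$, the equation becomes
\[
w'=[\varpi]M^{-1}\Big([\varpi]^{-2}b-\sum_{|\alpha|\geqslant2}x'_\alpha(\z_0)\,[\varpi]^{|\alpha|-2}\,w'^\alpha\Big).
\]
Its coefficients lie in $\Lambda$, and the right side has no linear term. Both $w'$ and the constant term have entries in a nilpotent ideal of $\W(A)$. Substituting the equation into itself finitely many times gives $w'\in\Lambda^n$. Thus $w\in\Lambda^n$, and \eqref{taylor} proves the claim.

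In the chart $y$, the polynomial $P$ has coefficients in $\cO$ and weighted degree at most $m$. By the claim, the values of these coefficients at $\z'$ have $v\geqslant0$, and $v(y_j^{(i)}(\z'))\geqslant-2\varrho\,ip^i$. Therefore $v(P(\z'))\geqslant-2\varrho m$. This says that the coefficients of $P_\beta$ have valuation at least $-2\varrho(m+\|\beta\|)$.
\end{proof}

\section{\bf The zero estimate}

We keep the chart $U$. For $0<\theta\leqslant1$, put
\[
D=n(\kappa+1)=\dim JU,\qquad C_1=D^2\,D!\,(D^2/\theta)^D,\qquad C_2=(4n+8)^nC_1.
\]

\begin{Theorem}\label{zero}
Suppose that $p>C_1$ and that $rp^\kappa$ divides $m$. Let $P\in H^0(\bX,\cE_m)$ be nonzero. Then the image in $\bX$ of the set
\[
\{\z\in JU:\ind_\z P>\theta m\}
\]
is contained in a finite union of proper irreducible subvarieties whose $H$-degrees have sum at most $C_2H^n$.
\end{Theorem}

\begin{proof}
\emph{A chain of subschemes.} Put $s=\theta m/D$. For $0\leqslant j\leqslant D$, let $\Sigma_j\subset JU$ be the subscheme defined by the $P_\beta$ with $\|\beta\|\leqslant js$. These subschemes decrease, and $\Sigma_0\neq JU$.

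A point of index greater than $\theta m$ lies in $\Sigma_D$. Choose nested irreducible components of $\Sigma_D,\dots,\Sigma_0$ through it. Their dimensions lie between $0$ and $D-1$, so two consecutive ones coincide. It therefore suffices to study the varieties $Z$ that are components of some $\Sigma_j$ with $j<D$, and that are contained in $\Sigma_{j+1}$.

For each such $Z$ fix one such $j$, and let $\mu(Z)$ be the length of $\Sigma_j$ at the generic point of $Z$.

\emph{B\'ezout's inequality.} Compactify $JU$ by $\bX\times(\P^n)^\kappa$, with hyperplane classes $\eta_1,\dots,\eta_\kappa$. Degrees are computed on closures. By Lemma \ref{index}(a) and Proposition \ref{poles}, the equations of $\Sigma_j$ are sections of the very ample class
\[
\cL=4mR+\sum_{i=1}^\kappa m_i\eta_i,\qquad m_i:=m/p^i\quad(0\leqslant i\leqslant\kappa).
\]
Take $c$ general linear combinations of these equations. Every component of $\Sigma_j$ of codimension $c$ is a component of their intersection, with at least the same length. Apply B\'ezout's inequality \cite[\S12.3]{Fu}, and sum over the $D^2$ pairs $(j,c)$:
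\begin{equation}\label{bezout}
\sum_Z\mu(Z)\deg_\cL Z\ \leqslant\ D^2\,\cL^D\ \leqslant\ D^2\,D!\,(4R)^n\prod_{i=0}^\kappa m_i^n.
\end{equation}

\emph{Lower bound for the degree.} Let $Z_i$ be the closure of the image of $Z$ in $\bX\times(\P^n)^i$. Put $q_0=\dim Z_0$ and $q_i=\dim Z_i-\dim Z_{i-1}$. The cycle $\eta_i^{q_i}\cdot Z_i$ pushes forward to a positive integer multiple of $Z_{i-1}$. Hence
\begin{equation}\label{degree}
\deg_\cL Z\ \geqslant\ \deg_{4R}(Z_0)\prod_{i=0}^\kappa m_i^{q_i}.
\end{equation}

\emph{Lower bound for the length.} Let $\z$ be a general closed point of $Z$, and put $T=T_\z Z$. Let $V_i$ be the span at $\z$ of the fields $\partial_{lj}$ with $l\leqslant i$. Among all these fields, select a basis of $T_\z JU/T$, taking as many as possible of level $0$, then of level $1$, and so on. If $c_i$ fields of level $i$ are selected, then
\[
c_0+\dots+c_i=n(i+1)-\dim(T\cap V_i).
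\]

The $\eps^{(i)}_j$ are formal coordinates at $\z$. The unselected ones restrict to a regular system of parameters on $Z$. Since $\z$ is general, $\Sigma_j$ is Cohen--Macaulay at $\z$ and has no other component there. So $\mu(Z)$ is the length of the slice of $\Sigma_j$ where the unselected coordinates vanish.

By Lemma \ref{index}(c), every equation of $\Sigma_j$ has index greater than $s$ at $\z$. The monomials of order at most $s$ in the selected coordinates are thus linearly independent on the slice. Count those in which each variable of level $i$ has exponent at most $s/(Dp^i)$. This gives
\begin{equation}\label{length}
\mu(Z)\ \geqslant\ (\theta/D^2)^D\prod_{i=0}^\kappa m_i^{c_i}.
\end{equation}

\emph{Comparison.} Put $\gamma_i=\sum_{l\leqslant i}(c_l+q_l-n)$. Truncation of Witt vectors is a homomorphism. Hence the projection to $\bX\times(\P^n)^i$ is injective on $V_i$, and it maps $T$ into the tangent space of $Z_i$ at a smooth point. It follows that
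\[
\gamma_i=\dim Z_i-\dim(T\cap V_i)\geqslant0,\qquad\gamma_\kappa=0.
\]
Summation by parts gives $\prod_im_i^{c_i+q_i-n}=p^{\gamma_0+\dots+\gamma_{\kappa-1}}\geqslant p^{\gamma_0}$. Combining \eqref{bezout}, \eqref{degree} and \eqref{length}, we find
\begin{equation}\label{key}
\sum_Zp^{\gamma_0(Z)}\deg_{4R}(Z_0)\ \leqslant\ C_1\,(4R)^n.
\end{equation}

\emph{No $Z$ dominates $\bX$.} We always have $c_0\geqslant1$. Otherwise the fields $\partial_{0j}$ would be tangent to $Z$, and so would their iterated $p$-th powers. By Lemma \ref{index}(d) these span the tangent bundle of $JU$, which contradicts $Z\neq JU$.

If $Z_0=\bX$, then $\gamma_0=c_0\geqslant1$, and \eqref{key} gives $p\leqslant C_1$. This is excluded, so every $Z_0$ is proper. Finally, $4R$ is numerically a multiple of $H$ by a factor between $1$ and $4n+8$. So \eqref{key} yields the stated bound on the degrees.
\end{proof}

\section{\bf Synthesis}

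\subsection{The constants}
By Demailly \cite{De93}, there is an explicit $r=r(n)$ such that $H=rK_X$ is very ample whenever $K_X$ is ample. Take $\kappa$ and $\tau$ from Theorem \ref{exist}, and put $\theta=\tau/(3\lambda)$. This fixes $C_1$ and $C_2$. Choose an integer $a\geqslant n+2$ with
\begin{equation}\label{a}
\binom{a-2}n>n\,a^{n-1}C_2,
\end{equation}
and set
\[
e_n=r(a+n+2)+1,\qquad c_n=\lceil2/\tau\rceil.
\]

Now let $X$ be a complex manifold as in the Main Theorem. Choose a finite map $\pi\colon X\to\P^n$ given by sections of $H$. Kodaira's theorem gives $H^i(X,jH)=0$ for $i>0$ and $j\geqslant2$. So the bundle $\pi_*\cO_X$, of rank $H^n$, is $(n+2)$-regular. Its twist by $n+2$ is globally generated, and therefore
\begin{equation}\label{h0}
h^0(X,aH)\geqslant\binom{a-2}n\,H^n.
\end{equation}

\subsection{Tame curves}
Consider maps $C\xrightarrow{u}Y\to X$, where $C$ is a smooth connected projective curve, $Y$ is smooth and projective, and the composite is nonconstant. We call the image of $C$ \emph{tame} if $C$ carries a line bundle $N$ with
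\[
0\leqslant\deg N\leqslant\tfrac\tau2\,K_X\cdot C,
\]
such that $u^*T_Y\otimes N$ is globally generated or ample.

\begin{Proposition}\label{tame}
Some nonzero section of $e_nK_X$ vanishes on all tame curves.
\end{Proposition}

\begin{proof}
Suppose not. Then there are finitely many points, lying on finitely many tame curves, such that evaluation at these points is injective on $H^0(X,e_nK_X)$.

Spread out $X$, $\pi$, these points and the data $(C,Y,N)$ over a subring of $\C$ that is smooth and of finite type over $\mathbb Z$. After localization, all the properties above hold on every geometric fibre. This includes \eqref{h0}, the generic \'etaleness of $\pi$, and the injectivity of evaluation. For a large prime $p>C_1$, the ring has a point with values in $k=\overline{\mathbb F}_p$. By smoothness it lifts to $W$. We make this base change.

On a smooth projective curve in characteristic $p$, an ample vector bundle has a globally generated Frobenius pullback \cite[\S7]{Ha}. So we may compose each map $\overline C\to\overline Y$ with an iterated $k$-linear Frobenius onto $\overline C$, and pull back $N$. Then $u^*T_{\overline Y}\otimes N$ is globally generated. The image of the curve and the ratio $\deg N/(K\cdot C)$ are unchanged.

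Take $P$ from Theorem \ref{exist}, with $m$ sufficiently divisible. By Theorem \ref{vanish}, above each point of our curves there is a jet where $P$ has index greater than $\theta m$. The section $z_0^{\tau m/r}P$ of $\cE_m$ has the same index as $P$ on $JU$. By Theorem \ref{zero}, our curves lie in the union of $\bX\setminus\overline U$ and of proper subvarieties $Z_0$ of total degree at most $C_2H^n$.

A nondegenerate projective variety has degree larger than its codimension. For $Z_0$ of dimension $q<n$, this gives
\[
h^0(Z_0,aH)\leqslant a^q\deg Z_0+q\leqslant n\,a^{n-1}\deg Z_0.
\]
By \eqref{a} and \eqref{h0}, some nonzero section of $aH$ on $\bX$ vanishes on all the $Z_0$. Multiply it by $z_0$ and by the equation of $R$. We obtain a nonzero section of $e_nK$ that vanishes at all the chosen points, a contradiction.
\end{proof}

\subsection{Subvarieties not of general type}

\begin{Lemma}\label{curves}
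Let $Y$ be a complex projective manifold of dimension $q\geqslant2$, neither uniruled nor of general type. Let $B$ be a big $\Q$-divisor on $Y$. Then the smooth curves $C\subset Y$ with $\Omega_Y|_C$ nef and $K_Y\cdot C+1\leqslant B\cdot C$ have Zariski dense union.
\end{Lemma}

\begin{proof}
Choose an ample $\Q$-divisor $A$ such that $(Y,A)$ is klt and $B-qA$ is $\Q$-effective. Since $Y$ is not uniruled, $K_Y$ is pseudoeffective \cite{BDPP}, so $K_Y+A$ is big. By \cite{BCHM}, the pair has a minimal model $Y\dashrightarrow Y'$. Write $A'$ for the transform of $A$. Then $L=K_{Y'}+A'$ is nef and big.

On a common resolution, $(K_Y+A)-L$ is effective. As $K_Y$ is not big, neither is the difference $L-A$ of nef classes. Siu's criterion \cite[Theorem 2.2.15]{Laz} gives $0<L^q\leqslant q\,A'\cdot L^{q-1}$. Hence
\[
K_{Y'}\cdot L^{q-1}<q\,A'\cdot L^{q-1}.
\]
The strict inequality persists for an ample $\Q$-divisor $L'$ close to $L$.

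Let $C$ be a general complete intersection of $q-1$ large multiples of $L'$. The inverse of $Y\dashrightarrow Y'$ is an open immersion away from a subset of codimension at least $2$, so we may view $C$ in $Y$. By Miyaoka's generic semipositivity theorem for non-uniruled normal varieties \cite{Mi87}, $\Omega_Y|_C$ is nef. Moreover $K_Y\cdot C<qA\cdot C\leqslant B\cdot C$, and the gap exceeds $1$ once the multiples are large.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Delta$ be the divisor of the section given by Proposition \ref{tame}.

Consider first an irreducible curve in $X$, with normalization $C$ of genus $g$. Take $Y=C$. Put $N=\cO_C$ if $g=0$, and $N=K_C$ otherwise. This shows that the curve is tame whenever $2g-2\leqslant\frac\tau2K_X\cdot C$. The second assertion follows. In particular, $\Delta$ contains all rational and elliptic curves, and hence all uniruled subvarieties.

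Let now $Y$ be a resolution of any other positive-dimensional subvariety that is not of general type. Apply Lemma \ref{curves} with $B$ the pullback of $\frac\tau2K_X$. On each resulting curve $C$, the bundle $T_Y\otimes K_Y=\Lambda^{q-1}\Omega_Y$ is nef. Let $N$ be $K_Y|_C$ twisted by one point. Then $T_Y|_C\otimes N$ is ample, and the image of $C$ is tame. These curves are dense in the subvariety, which therefore lies in $\Delta$.
\end{proof}

Corollary \ref{hyp} follows, because $K_X=\cO_X(d-n-2)$ and sections of $\cO_X(j)$ are restrictions of homogeneous polynomials.

\section{\bf Observations about Green--Griffiths jet differentials}

One might hope to obtain $\Delta$ by projecting the common zeros of ordinary negatively twisted jet differentials. Diverio and Rousseau \cite{DR} showed that this fails for products and for certain locally symmetric varieties. Their argument for products also applies to some of the simplest manifolds covered by the Main Theorem, including the generic ones.

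\begin{Proposition}
Let $1\leqslant s\leqslant(n-3)/2$. Let $X\to\P^n$ be the double cover branched along any smooth hypersurface $\{G=0\}$ of degree $2(n+1+s)$, so that $K_X$ is ample. Through a general point of $X$ there passes an immersed disc that is annihilated by every section of $E^{GG}_{\kappa,m}T_X^*\otimes\mathcal A^{-1}$, for all $\kappa$, all $m$ and all ample $\mathcal A$.
\end{Proposition}

\begin{proof}
Consider the polynomials in $t$ of degree at most $2(n+1+s)$ with constant term $1$. Those of the form $\varphi\psi^2$, with $\deg\varphi\leqslant2s+4$ and $\deg\psi\leqslant n-1$, form a closed subvariety of codimension $n-1$.

Fix $x$ with $G(x)\neq0$, and let $y$ range over a complement of $\C x$ in $\C^{n+1}$. The polynomial $G(x+ty)/G(x)$ lies in this subvariety for $y=0$. By the dimension theorem, it does so for some $y\neq0$ as well. The preimage in $X$ of the corresponding line has components of geometric genus at most $s+1$.

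Hence there is a smooth family of curves $\mathcal C\to S$ of genus $g\leqslant s+1$, with $\dim S=n-1$, and a dominant map $\mathcal C\to X$. Since $X$ is of general type, $g\geqslant2$. The curves are hyperelliptic, so they depend on at most $2s+1<n-1$ moduli. The family is therefore trivial over some disc $\mathbb D$ through a general point of $S$. This gives a map $\Phi\colon\mathbb D\times C\to X$ that is an immersion at a preimage of the given general point.

Evaluate a jet differential on the discs $\Phi(\cdot,c)$ at a fixed point of $\mathbb D$. As a function of $c$, the result is a holomorphic section of the pullback of $\mathcal A^{-1}$ to $C$. This bundle has negative degree, so the section is zero.
\end{proof}

Witt jets escape this obstruction because of Lemma \ref{index}(d): the vector fields of level zero generate all the others. The price is that the curves under study must be reduced modulo $p$. We know of no way to do this for a transcendental entire curve.

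\end{document}
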